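\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\msh}{\mu sh}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{re}
\DeclareMathOperator{\Int}{int}
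\DeclareMathOperator*{\colim}{colim}

\title[Perverse microsheaves without a circle action]{Perverse microsheaves without a circle action, and extension in codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that microstalks define a $t$-structure on microsheaves along any Lagrangian subvariety of any complex symplectic manifold. Neither exactness nor a $\C^*$-action is needed. This settles a question of C\^ot\'e, Kuo, Nadler and Shende. The heart is locally a category of Stokes filtered local systems. From this description we obtain the codimension-three theorem of Kashiwara and Vilonen with coefficients in an arbitrary commutative ring.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complex constructible sheaf on a complex manifold $M$ is perverse exactly when its normalized microstalks lie in degree zero \cite[Thm.~10.3.12]{KS}. This condition is local in $T^*M$, so it makes sense on other complex symplectic manifolds. Truncation is harder to localize. The perverse truncation functors are built from a stratification of $M$, and to apply them to a microsheaf one must first represent it by a complex constructible sheaf. This can be done near a whole $\C^*$-orbit, which is the setting of the theory of Waschkies \cite{W}, following Andronikof \cite{A}.

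Fix a commutative ring $R$ of coefficients. C\^ot\'e, Kuo, Nadler and Shende \cite{CKNS} attach to an exact complex symplectic manifold $W$ a sheaf of stable categories $\msh_{W,\C-c}$, together with canonical microstalks. They prove that the degrees of the microstalks define a $t$-structure when the Liouville field generates a $\C^*$-action of weight one, and then only over invariant open sets \cite[Thms.~1.5, 1.6]{CKNS}. They leave open whether $\msh_{W,\C-c}$ itself has such a $t$-structure; see the sentence after their Definition~1.4. The sequel \cite{CKNS2} treats actions of other nonzero weights, using a variant of the category. For non-exact manifolds, Gunningham and Safronov \cite{GS} propose to use microsheaves on the symplectization of a local contactification. This restores a weight-one action, but changes the category: a point yields local systems on $\C^*$ instead of $R$-modules.

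Our first aim is to remove all of these hypotheses. Let $X$ be a complex symplectic manifold of complex dimension $2n$, and let $\Lambda\subset X$ be a Lagrangian subvariety with arbitrary singularities. There is a sheaf of stable categories $\msh_\Lambda$ on $\Lambda$, which is the one of \cite{CKNS} when $X$ is exact and $\Lambda$ is conic (Section~\ref{sec:setup}). Let $\msh_\Lambda^{\le0}$ and $\msh_\Lambda^{\ge0}$ consist of the objects whose microstalks at smooth points of $\Lambda$ lie in degrees $\le0$ and $\ge0$, respectively.

\begin{theorem}\label{thm:t}
For every open $\Omega\subset\Lambda$, the pair $(\msh^{\le0}_\Lambda(\Omega),\msh^{\ge0}_\Lambda(\Omega))$ is a $t$-structure on $\msh_\Lambda(\Omega)$. Truncation commutes with shrinking $\Omega$ and with enlarging $\Lambda$.
\end{theorem}

\begin{corollary}\label{cor:question}
For every exact complex symplectic manifold $W$, the pair of subcategories in \cite[Def.~1.4]{CKNS} is a $t$-structure on $\msh_{W,\C-c}$.
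\end{corollary}

The $t$-structures of \cite[Thms.~1.5, 1.6]{CKNS} are recovered by taking sections over invariant open sets. Our proof does not use them. We write $\cP_\Lambda$ for the heart, a stack of abelian categories on $\Lambda$. The statement of \cite{CKNS} on Hom sheaves also extends.

\begin{theorem}\label{thm:hom}
For $\cF,\cG\in\msh_\Lambda(\Lambda)$, the sheaf $\sHom(\cF,\cG)[n]$ is complex constructible. If $\cF,\cG\in\cP_\Lambda$, it lies in perverse degrees $\ge0$. If in addition the microstalks of $\cF$ are projective, for instance if $R$ is a field, it is perverse.
\end{theorem}

The last hypothesis cannot be dropped, as one sees from $X=\mathrm{pt}$, $R=\Z$ and $\cF=\cG=\Z/2$.

Our second aim concerns the singularities of $\Lambda$. Kashiwara and Vilonen \cite[Thm.~1.1]{KV} proved that microlocal perverse sheaves on a conic Lagrangian in $T^*M$ extend uniquely across analytic subsets of codimension three. Their proof uses microdifferential operators, so it requires a coefficient field of characteristic zero. They note that they do not know whether the result holds beyond that case. We show that it does.

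\begin{theorem}\label{thm:three}
Let $R$, $X$ and $\Lambda$ be arbitrary. Let $Y\subset\Lambda$ be a closed analytic subset of codimension at least three, or more generally a closed subanalytic subset of real codimension at least six. Then restriction $\cP_\Lambda(\Lambda)\to\cP_\Lambda(\Lambda\setminus Y)$ is an equivalence.
\end{theorem}

\vspace{2mm}

The proofs use real sheaves in place of complex constructible ones. We project $\Lambda$ finitely onto a ball $U\subset\C^n$ and represent a germ of a microsheaf by a sheaf on $U\times\R$. This is a family of filtered complexes. The main point, Proposition~\ref{prop:split}, is that holomorphicity forces the filtrations to split. Perverse truncation then turns out to be the \emph{ordinary} truncation of sheaves on $U\times\R$. For Theorem~\ref{thm:three} we must find such a representative on a shell around $Y$. The local representatives form a gerbe with unipotent automorphism groups. We filter these groups by action and show by Morse theory that the obstruction groups vanish.

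Several of the ideas have earlier sources. Stokes data are encoded by sheaves with an extra real variable in \cite{DK2}, and by sheaves along Legendrian links in \cite{STWZ}. That a half turn produces an opposite filtration is classical in Stokes theory; see \cite{HS}. Induction on action is used to quantize spectral curves in \cite{Ku}. The index estimate is that of Andreotti and Frankel \cite{AF}.

\section{Microsheaves on complex symplectic manifolds}\label{sec:setup}

Sheaves take values in the unbounded derived $\infty$-category $D(R)$, and functors are derived unless we say otherwise. Stalks are subject to no finiteness condition, so our constructible sheaves are the weakly constructible sheaves of \cite{KS}. As in \cite{NS,CKNS}, we use the results of \cite{KS} for unbounded complexes; see \cite{RS}. We write $ss(F)$ for the microsupport and $ss^\infty(F)$ for its image in the cosphere bundle. For subanalytic geometry we refer to \cite{DM}.

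\subsection{The sheaf of categories}

Let $\Lambda\subset(X,\omega)$ be a locally closed Lagrangian subvariety. D'Agnolo and Kashiwara \cite[Prop.~2.5.3]{DK} prove the following. A neighborhood of $\Lambda$ carries a principal $\C$-bundle with a connection form $\alpha$ of curvature $\omega$, together with a Legendrian subvariety which maps homeomorphically onto $\Lambda$. The germ of these data along $\Lambda$ is unique up to unique isomorphism.

The quotient of this bundle by $i\R$ is a real contact manifold with contact form $\re\alpha$. Its contact distribution is pulled back from $TX$, so it has the canonical Maslov datum of \cite[\S\S3, 5.2]{CKNS}. We let $\msh_\Lambda$ be the sheaf of categories of microsheaves \cite{NS} supported on the lift of $\Lambda$. At each smooth point of $\Lambda$, a microsheaf has a microstalk in $D(R)$, whose isomorphism class is well defined and locally constant \cite[\S5.2]{CKNS}.

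If $\Lambda$ is closed in $\Lambda'$, uniqueness of the lift makes $\msh_\Lambda$ a full subcategory of $\msh_{\Lambda'}$. If $X=W$ is exact and $\Lambda$ is conic, the lift is $\Lambda\times\{0\}\subset W\times\C$. Thus $\msh_{W,\C-c}(\Omega)$ is the union of the categories $\msh_\Lambda(\Lambda)$, over the conic $\Lambda$ which are closed in $\Omega$.

\subsection{Charts}

Choose holomorphic Darboux coordinates $(x,\xi)$ at $p\in\Lambda$. The projectivized tangent cone of $\Lambda$ has dimension $n-1$ in $\mathbb P^{2n-1}$, on which the linear symplectic group acts transitively. After a generic linear change of coordinates it therefore misses $\{x=0\}$. A neighborhood of $p$ in $\Lambda$, which we rename $\Lambda$, is then closed in $T^*U$ for a ball $U\subset\C^n$, and
\[\pi:\Lambda\to U\]
is proper with finite fibers. We call this a \emph{chart}. We may arrange that $p$ is the only point of its fiber, and then say that the chart is \emph{centered} at $p$. The same coordinates give a smaller chart centered at any other point.

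The Legendrian lift is the graph of a continuous function $f$ on $\Lambda$ with $df=\xi\,dx$. As on any subanalytic isotropic set, this identity holds along all subanalytic arcs, including those in the singular locus. After shrinking $U$, the graph is globally subanalytic and $|\xi|\le L$ for some constant $L$. There is a nowhere dense analytic subset $\Delta\subset U$ off which $\Lambda$ is locally a disjoint union of graphs of forms $df_i$, where the $f_i$ are the branches of $f$. We put $u_i=\re f_i$.

Regard the real jet space $J^1U$ as an open subset of $S^*(U\times\R)$, by sending $(x,\xi,t)$ to the covector $dt-\xi$ at $(x,t)$. Then $ss^\infty(R_{\{t<u\}})$ is the $1$-jet $j^1u$. Put
\[\Lambda_\R=\{(x,\re(\xi\,dx),\re f)\}\subset J^1U.\]
Its projection to $U\times\R$ is the \emph{front}.

The cotangent fibers are a complex polarization, and so induce the canonical grading \cite[Lem.~3.2]{CKNS}. Hence in a chart $\msh_\Lambda$ is the usual sheaf of microsheaves along $\Lambda_\R\subset S^*(U\times\R)$, whose Hom sheaves are given by $\mu hom$ \cite[\S4]{CKNS}. Off $\Delta$ the sheets are transverse to the polarization. We may therefore normalize the identification so that $A_{\{t<u_i\}}$ has microstalk $A$, for every sheet and every $A\in D(R)$.

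\section{Families of filtered complexes}\label{sec:filtered}

In this section we fix a chart, and $U'$ denotes an open subset of $U$.

\subsection{Sheaves of bounded slope}

A sheaf $F$ on $U'\times\R$ has \emph{slope at most $L$} if every covector $\zeta+\tau\,dt$ in $ss(F)$ satisfies $|\zeta|\le L\tau$. An example is $R_{\{t<u\}}$ for an $L$-Lipschitz function $u$. Pullback of such a sheaf along any smooth map to $U'$ is noncharacteristic, so the new microsupport is bounded by pulling back $1$-jets \cite[Prop.~5.4.13]{KS}.

In particular, the restriction $G$ of $F$ to a vertical line has $ss(G)\subset\{\tau\ge0\}$. For such a sheaf, $\Gamma([t,t'],G)=G_{t'}$. This gives \emph{transition maps} $G_{t'}\to G_t$ for $t\le t'$, and $G_t=\colim_{t'\downarrow t}G_{t'}$.

\begin{lemma}\label{lem:slope}
\begin{enumerate}
\item Sheaves of slope at most $L$ are closed under direct sums, cones and standard truncations. Hence those in degree zero are closed under taking images.
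\item Let $S\subset J^1U'$ be closed, with finite fibers over $U'$. If $F$ has bounded slope and $ss^\infty(F)\subset S$ over $U'\setminus\Delta$, then $ss^\infty(F)\subset S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Only truncation needs an argument. The cone $\{|\zeta|\le L\tau\}$ is an intersection of half-spaces $\{\langle\cdot,v\rangle\ge0\}$. Work on a box $B\times J$, where $J$ is an interval in the direction $v$. By \cite[Props.~3.5.3, 5.2.3]{KS}, the microsupport lies in the half-space if and only if the sheaf is pulled back from the coarser topology in which $J$ has only the rays in one fixed direction as open sets. Pullback commutes with truncation.

(2) By induction over a stratification, assume that $\Delta$ is a submanifold of real codimension at least two. Suppose that $(x,\xi,t)\in ss^\infty(F)\setminus S$. Since $S$ has finite fibers, there is a real function $h$ vanishing on $\Delta$ such that $dh_x\ne0$ and the line $(x,\xi+\R\,dh_x,t)$ misses $S$. Away from $S$ the microsupport lies in $\{h=0\}$. By involutivity it is there a union of Hamiltonian trajectories of $h$ \cite[Prop.~6.5.2, Thm.~6.5.4]{KS}. So it contains the whole line, which contradicts the bound on the slope.
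\end{proof}

\subsection{Representing germs}

Let $\cT(U')$ be the category of sheaves $E$ on $U'\times\R$ which satisfy $ss^\infty(E)\subset\Lambda_\R$ and vanish above the front. This is a sheaf of categories on $U$, and microlocalization is a functor
\[\mu:\cT\to\pi_*\msh_\Lambda.\]

Below the front, $E$ is pulled back from a local system $V$ on $U'$. Writing $pr$ for the projection to $U'$, the unit $E\to pr^!pr_!E$ is a map $\beta:E\to pr^*V$. On stalks it is the transition map to $t\ll0$. The front is closed and has finite fibers, so for every $(x,t)$ we have an isomorphism of arrows
\begin{equation}\label{eq:nearby}
(E_{x,t}\to V_x)\cong(E_{x',t+\epsilon}\to V_{x'})
\end{equation}
whenever $\epsilon>0$ is small and then $x'$ is close enough to $x$.

The \emph{heights} of $x$ are the values of $\re f$ on $\pi^{-1}(x)$. A germ $E\in\cT_x$ is \emph{pure of height $c$} if the part of $ss^\infty(E)$ over $x$ lies in $\{t=c\}$. The next lemma is a standard consequence of microlocal cutoff; compare \cite{Gu,NS}.

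\begin{lemma}\label{lem:pure}
The functor $\mu$ is an equivalence from pure germs of height $c$ at $x$ to $\prod_q(\msh_\Lambda)_q$, where $q$ runs over the points of $\pi^{-1}(x)$ with $\re f(q)=c$.
\end{lemma}

\begin{proof}
Put $m=(x,c)$. Consider the boxes $Q=B\times I$ about $m$ for which $\bar I$ contains no other height and the front misses $\bar B\times\partial I$. They form a neighborhood basis. If $ss^\infty(F)\subset\Lambda_\R$ on $Q$, then propagation in $t$ gives $\Gamma(Q,F)=F_m$. Extending constantly in $t$, we identify pure germs with germs at $m$ of such sheaves $F$ with $F_m=0$.

Let $F,F'$ be two of these. By the Sato triangle \cite[Thm.~4.3.2]{KS}, the fiber of
\[\sHom(F,F')_m\to\Gamma(S^*_m,\mu hom(F,F'))=\textstyle\prod_q\mu hom(F,F')_q\]
is a shift of the stalk of $\sHom(p_2^*F,p_1^!F')$ at $(m,m)$. This stalk is
\[\colim_Q\Hom(\Gamma_c(Q,F),\Gamma(Q,F'))=0.\]
So $\mu$ is fully faithful.

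An object of $(\msh_\Lambda)_q$ is represented by a sheaf $F$ whose microsupport near $q$ lies in $\Lambda_\R$. Since $q$ is isolated in $\Lambda_\R\cap S_m^*$, the refined cutoff \cite[Prop.~6.1.4]{KS} lets us assume that $ss^\infty(F)\cap S^*_m\subset\{q\}$. Then $ss^\infty(F)\subset\Lambda_\R$ on a small box $Q$. The cone of $(F_m)_Q\to F$ is a pure germ representing the same object.
\end{proof}

\subsection{Splitting}

We say that $E\in\cT(U')$ is \emph{split at $x$} if $E_{x,t}\to V_x$ has a retraction for every $t$. It is \emph{split} if this holds at every $x\in U'$.

\begin{lemma}\label{lem:split}
If $E$ is split at $x$, its germ at $x$ is a direct sum of pure germs. If also $x\notin\Delta$, then near $x$
\begin{equation}\label{eq:graded}
E\cong\textstyle\bigoplus_i(A_i)_{\{t<u_i\}},
\end{equation}
where the $A_i$ are the microstalks. If $U'$ is connected and $E$ is split at one point of $U'\setminus\Delta$, then $E$ is split.
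\end{lemma}

\begin{proof}
Let $b$ lie strictly between two consecutive heights, and put $A=E_{x,b}$. Take a ball $B\ni x$ over which the front misses $\{t=b\}$. On $B\times(-\infty,b]$, propagation gives a map from the constant sheaf $A$ to $E$, which is invertible near $t=b$. It has a retraction, namely $\beta$ followed by a retraction $V_x\to A$. Thus $E=A\oplus E^-$ on this region, where $E^-$ vanishes near $t=b$. Gluing the summand $A$ to $E|_{t\ge b}$, we get $E=E^+\oplus E^-$, with microsupports above and below $b$. Both summands are split at $x$, and induction gives the first claim.

At a smooth point of $\Lambda$, the stalk of $\msh_\Lambda$ is $D(R)$ \cite[Prop.~6.6.1]{KS}. So \eqref{eq:graded} follows from Lemma~\ref{lem:pure}. The set of points where $E$ is split is closed by \eqref{eq:nearby}, and it meets $U'\setminus\Delta$ in an open set by \eqref{eq:graded}. Since $U'\setminus\Delta$ is connected and dense, the last claim follows.
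\end{proof}

In general, objects of $\cT$ need not be split. If $u_1<u_2$ everywhere, the cone of the inclusion $R_{\{t<u_1\}}\to R_{\{t<u_2\}}$ is an example. This cannot happen when the sheets come together at a point.

\begin{proposition}\label{prop:split}
In a chart centered at $p$, every $E\in\cT(U)$ is split.
\end{proposition}

\begin{proof}
We first rotate the phase of $f$. Take a small disk through $\pi(p)$ in a complex line not contained in $\Delta$. Pass to a ramified cover, with coordinate $z$, on which the branches of $f$ are single valued. Let $h_i(z)$ be the distinct holomorphic functions so obtained. They all take the value $f(p)$ at $z=0$. Hence, for small $r$ and $i\ne j$, the function $(h_i-h_j)(re^{i\phi})$ is nowhere zero and its argument has positive derivative in $\phi$. It follows that, for each real $\theta$, the $1$-jets of the functions
\[\phi\mapsto\re\big(e^{i\theta}h_i(re^{i\phi})\big)\]
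are disjoint. They form a compact Legendrian link $L_\theta\subset J^1S^1$, which moves by Legendrian isotopy.

The pullback of $E$ to the circle $|z|=r$ has microsupport in $L_0$. Extend the isotopy to a compactly supported contact isotopy. By \cite[Thm.~3.7, Prop.~3.12]{GKS}, a sheaf microsupported in $L_0$ extends to a sheaf on $S^1\times J\times\R$ microsupported in the movie of $L_\theta$, where $J$ is an open interval containing $[0,\pi]$. Restrict this extension to $\phi=0$. We obtain a sheaf $G$ on $J\times\R$ with
\[ss^\infty(G)\subset\textstyle\bigcup_ij^1w_i,\qquad w_i(\theta)=\re(e^{i\theta}h_i(r)).\]
It vanishes above the graphs of the $w_i$ and is constant, with value $V$, below them. Its restriction to $\theta=0$ is that of $E$ to the vertical line over a point of $U\setminus\Delta$.

We now show that the filtrations at $\theta=0$ and $\theta=\pi$ are opposite. Fix $a$ different from all $w_i(0)$. For $y\in\R$, put $v_y(\theta)=a\cos\theta+y\sin\theta$, and let $G^y$ be the restriction of $G$ to the graph of $v_y$. Each $v_y-w_i$ has exactly one zero in $[0,\pi]$, and this zero is simple and interior. The pullback of $G$ to the $(\theta,y)$-plane is therefore locally constant near $\theta=0,\pi$, and every nonzero covector in its microsupport has a nonzero $d\theta$ component. By \cite[Prop.~5.4.4]{KS}, $\Gamma([0,\pi],G^y)$ is independent of $y$.

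Let $y\gg0$. Then $v_y-w_i$ is positive at $\pi/2$, so it increases at a zero in $[0,\pi/2]$ and decreases at a zero in $[\pi/2,\pi]$. Hence the sections of $G^y$ over either half are given by its stalk at $\pi/2$, which vanishes. Thus $\Gamma([0,\pi],G^y)=0$.

For $y\ll0$ the signs are reversed. The sections over the two halves are $G_{0,a}$ and $G_{\pi,-a}$, and the stalk at $\pi/2$ is $V$. By Mayer--Vietoris,
\[G_{0,a}\oplus G_{\pi,-a}\to V\]
is an isomorphism. Comparing with the constant sheaf through $\beta$ shows that its components are the transition maps. So $G_{0,a}\to V$ has a retraction. The excluded values of $a$ are covered by \eqref{eq:nearby}, and Lemma~\ref{lem:split} finishes the proof.
\end{proof}

\section{The perverse $t$-structure}

\subsection{Truncation}

\begin{proof}[Proof of Theorem~\ref{thm:t} and Corollary~\ref{cor:question}]
Take a chart centered at $p$, and let $E\in\cT(U)$. By Proposition~\ref{prop:split}, $E$ has the form \eqref{eq:graded} locally off $\Delta$. Its standard truncations $\tau^{\le0}E$ and $\tau^{\ge1}E$ have the same form there. They have bounded slope by Lemma~\ref{lem:slope}(1), so they lie in $\cT(U)$ by Lemma~\ref{lem:slope}(2).

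By \eqref{eq:nearby} and \eqref{eq:graded}, each stalk of $E$ is a finite sum of microstalks, and each microstalk is a summand of a stalk. So $\mu(E)$ lies in $\msh_\Lambda^{\le0}$, respectively $\msh_\Lambda^{\ge0}$, exactly when $E$ lies in standard degrees $\le0$, respectively $\ge0$. Lemma~\ref{lem:pure} gives $\cT_{\pi(p)}\simeq(\msh_\Lambda)_p$. Hence our pair is a $t$-structure on every stalk of $\msh_\Lambda$.

Let $\cF\in\msh_\Lambda^{\le0}(\Omega)$ and $\cG\in\msh_\Lambda^{\ge1}(\Omega)$. The stalks of $\sHom(\cF,\cG)$ lie in degrees $\ge1$, hence so do its sections. Because of this orthogonality, the space of truncation triangles of an object is empty or contractible on each open set. Such triangles exist near every point, so they glue. This gives the $t$-structure on $\msh_\Lambda(\Omega)$. Restriction and enlargement of $\Lambda$ preserve both subcategories, and so commute with truncation.

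Finally, in a centered chart let $\Lambda'$ be the union of the components on which $E$ has nonzero microstalk. By \eqref{eq:graded} and Lemma~\ref{lem:slope}(2), $ss^\infty(E)=\Lambda'_\R$. So the support of a microsheaf is a union of components of $\Lambda$, and testing microstalks on its smooth locus gives the same subcategories. Taking the union over conic $\Lambda$ proves the corollary.
\end{proof}

\subsection{The heart}

We continue to work in a chart.

\begin{definition}
A \emph{Stokes structure} on $U'$ is a local system $V$ of discrete $R$-modules on $U'$, together with functions $\nu_x:V_x\to\R\cup\{\infty\}$ for $x\in U'\setminus\Delta$. We require that locally on $U'\setminus\Delta$ there is a decomposition of local systems $V=\bigoplus V_i$ for which
\[\nu_x\big(\textstyle\sum v_i\big)=\min\{u_i(x):v_i\ne0\}.\]
A morphism is a map of local systems which does not decrease $\nu$. We write $\St$ for the resulting stack on $U$.
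\end{definition}

If $v\ne0$ is a section of $V$ on a ball, then $x\mapsto\nu_x(v)$ is locally $L$-Lipschitz off $\Delta$. Since $\Delta$ has real codimension at least two, this function extends to an $L$-Lipschitz function on the ball. Thus $\nu_x$ is defined for every $x\in U'$. Let $E(V)\subset pr^*V$ be the subsheaf with stalks
\[E(V)_{x,t}=\{v\in V_x:\nu_x(v)>t\}.\]

\begin{theorem}\label{thm:stokes}
The functor $V\mapsto E(V)$ identifies $\St$ with the split objects of $\cT$ whose microstalks lie in degree zero. In a chart centered at $p$, it induces an equivalence $\St_{\pi(p)}\simeq(\cP_\Lambda)_p$.
\end{theorem}

\begin{proof}
On a ball, $E(V)$ is the image of $\bigoplus_{v\ne0}R_{\{t<\nu(v)\}}\to pr^*V$, so it has slope at most $L$. Off $\Delta$ it has the form \eqref{eq:graded}. It therefore lies in $\cT$ by Lemma~\ref{lem:slope}, and it is split by Lemma~\ref{lem:split}. Maps $E(V)\to E(V')$ correspond, through $\beta$, to maps $V\to V'$ which respect these subsheaves. So the functor is fully faithful.

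Let $E$ be split with microstalks in degree zero. Then $E$ lies in degree zero, $\beta$ is injective, and \eqref{eq:graded} defines a Stokes structure on $V$. The subsheaves $E$ and $E(V)$ agree off $\Delta$, hence everywhere by \eqref{eq:nearby}. The last claim follows from Lemma~\ref{lem:pure} and Proposition~\ref{prop:split}.
\end{proof}

\begin{example}
For the node $\xi^2=x^2$, the functions $\pm\re x^2/2$ cross along four rays. A Stokes structure is a module with four cyclically ordered submodules, adjacent ones being complementary. Write the third and fourth as graphs over the first and second. The result is a pair of maps $a:V_1\to V_2$ and $b:V_2\to V_1$ with $1-ab$ invertible. This is the familiar description of perverse sheaves on a disk with one singular point.
\end{example}

\subsection{The gerbe of lifts}

For an endomorphism $\varphi$ of the local system underlying a Stokes structure $V$, put
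\[\nu_x(\varphi)=\inf_{v\ne0}\big(\nu_x(\varphi v)-\nu_x(v)\big).\]
We have $\nu_x(\varphi\varphi')\ge\nu_x(\varphi)+\nu_x(\varphi')$. For $\varphi\ne0$, the function $\nu(\varphi)$ is $2L$-Lipschitz on balls and is bounded independently of $\varphi$. Given a continuous function $a$, let $\cE^{>a}$ be the sheaf of those $\varphi$ with $\nu(\varphi)>a$. Germs of $\cE^{>0}$ are nilpotent morphisms of Stokes structures.

A \emph{lift} of $\cF\in\pi_*\cP_\Lambda(U')$ is a Stokes structure $V$ together with an isomorphism $\mu(E(V))\cong\cF$.

\begin{lemma}\label{lem:gerbe}
The lifts of $\cF$ form a gerbe on $U'$. The sheaf of automorphisms of a lift is $1+\cE^{>0}$.
\end{lemma}

\begin{proof}
Fix $x$. Applying Theorem~\ref{thm:stokes} at each point of $\pi^{-1}(x)$ and taking the direct sum gives a lift near $x$. By Lemma~\ref{lem:split}, the germ of any lift is a sum $\bigoplus_cV^c$ of pure germs. By Lemma~\ref{lem:pure}, any two lifts are thus isomorphic near $x$.

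The function $\nu_x$ equals $c$ on $V^c\setminus0$. So a germ $\varphi$ of an endomorphism of the Stokes structure has no components $V^c\to V^{c'}$ with $c'<c$. The functor $\mu$ kills the components with $c'>c$, and it is faithful on those with $c'=c$. Hence $\mu(\varphi)=0$ if and only if $\nu_x(\varphi)>0$.
\end{proof}

\section{Morse theory and Hom sheaves}

\subsection{The difference Legendrian}

In a chart, put
\[\Sigma=\{(x,\xi'-\xi,t'-t):(x,\xi,t),(x,\xi',t')\in\Lambda_\R\}\subset J^1U.\]
We denote its points by $(x,\eta,g)$. The set $\Sigma$ is subanalytic, and proper with finite fibers over $U$. We have $|\eta|\le2L$ on $\Sigma$, and $dg=\eta$ along subanalytic arcs. Off $\Delta$, it is the union of the $1$-jets of the pluriharmonic functions $g_{ij}=u_j-u_i$.

A \emph{$\Sigma$-sheaf} is a sheaf $H$ on $U'\times\R$ with $ss^\infty(H)\subset\Sigma$ which, locally off $\Delta$, has the form $\bigoplus_{i,j}(H_{ij})_{\{t<g_{ij}\}}$. We call the $H_{ij}$ its \emph{coefficients}. Write $H^{>a}$ for the restriction of $H$ to the graph of a continuous function $a$. For $a\le b$, let $H^{(a,b]}$ be the cone of the transition map $H^{>b}\to H^{>a}$.

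For example, a Stokes structure $V$ gives a sheaf $\cE$ with stalks $\cE_{x,t}=\{\varphi:\nu_x(\varphi)>t\}$. The argument used for $E(V)$ in Theorem~\ref{thm:stokes} shows that $\cE$ is a $\Sigma$-sheaf. Its coefficients are the underived modules $\Hom_R(V_i,V_j)$, and the two meanings of $\cE^{>a}$ agree.

In Section~\ref{sec:three} the sheaf $H$ will exist only locally, while the cones $H^{(a,b]}$ will glue when $b-a$ is small. The following notion covers this case. Let $w$ be a positive continuous function on a compact set $K\subset U$. A \emph{window of width $w$} is a sheaf $\cA$ on
\[\{(x,t,t')\in K\times\R^2:0\le t'-t\le w(x)\}\]
which, locally on $K$, is the cone of the transition map $H_{x,t'}\to H_{x,t}$ of some $\Sigma$-sheaf. Its coefficients are those of these $\Sigma$-sheaves. We write $\cA^{(a,b]}$ for its pullback along $x\mapsto(x,a(x),b(x))$.

\begin{lemma}\label{lem:morse}
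Let $N\subset\C^n$ be a real affine subspace with $N\cap U\not\subset\Delta$, and let $K\subset N\cap U$ be a compact domain in $N$ with smooth boundary. Let $a<b$ be smooth functions on $K$, put $a_s=(1-s)a+sb$, and let $\cA$ be a window of width $b-a$. Assume:
\begin{itemize}
\item[(B)] there are no $s\in[0,1]$ and $(x,\eta,g)\in\Sigma$ such that $x\in\partial K$, $g=a_s(x)$, and $\eta|_N-da_s$ is a nonnegative multiple of the inward conormal.
\end{itemize}
Then $\Gamma(K,\cA^{(a,b]})$ is a filtered colimit of finite iterated extensions of objects $H_{ij}[-\iota]$. Here $\iota$ is the index of the Hessian of some $g_{ij}|_N-a_s$ at a point where this Hessian is nondegenerate. The same holds for $\Gamma_c(\Int K,\cA^{(a,b]})$ if \emph{(B)} is assumed with the outward conormal.
\end{lemma}

\begin{proof}
By compactness, (B) persists when a small affine function $\ell$ is added to both $a$ and $b$. The map $(x,s,\ell)\mapsto j^1(a_s+\ell)(x)$ is a submersion to $J^1N$. The part of $\Sigma$ over $N\cap\Delta$ has dimension less than $\dim N$. By Sard's theorem, for almost every $\ell$ the map $(x,s)\mapsto j^1(a_s+\ell)(x)$ misses the image of this part, and meets each $j^1(g_{ij}|_N)$ transversally and only where $s\ne0,1$.

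Choose such functions $\ell_k$ decreasing to $0$ on $K$. Then $\cA^{(a,b]}=\colim_k\cA^{(a+\ell_k,b+\ell_k]}$, and both functors of sections commute with this colimit. So we may assume that $\ell=0$ is generic. There are then finitely many \emph{tangencies}, that is, pairs $(x,s)$ with $j^1a_s(x)$ in the image of $\Sigma$. Each lies in $\Int K\setminus\Delta$, and is a nondegenerate critical point of every $g_{ij}|_N-a_s$ whose $1$-jet vanishes there.

Let $G$ be the pullback of $\cA$ to $K\times[0,1]$ along $(x,s)\mapsto(x,a_s(x),b(x))$, and let $G'$ be its pushforward to $[0,1]$. Then $G'_0=\Gamma(K,\cA^{(a,b]})$ and $G'_1=0$. For $s_0\in(0,1]$, proper base change gives
\[(\Gamma_{\{s\ge s_0\}}G')_{s_0}=\Gamma(K,\Phi),\qquad\Phi=(\Gamma_{\{s\ge s_0\}}G)|_{s=s_0}.\]
Locally on $K$, let $H'$ be the pullback of $H$ along $(x,s)\mapsto(x,a_s(x))$. The sheaves $G$ and $H'$ differ by a sheaf pulled back from $K$, so $\Phi$ can be computed from $H'$. By \cite[Props.~5.4.13, 5.4.14]{KS}, the microsupport of $H'$, extended by zero from $K$ to $N$, consists of covectors
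\[\tau\big((b-a)\,ds+da_s-\eta|_N\big)+\zeta.\]
Here $\tau\ge0$, we have $(x,\eta,a_s(x))\in\Sigma$ if $\tau>0$, and $\zeta$ is zero or an inward conormal. By (B), $\Phi$ is supported at the tangencies.

Near a tangency, $H'$ is the sum of the sheaves $(H_{ij})_{\{s<k_{ij}\}}$, where $k_{ij}=(g_{ij}-a)/(b-a)$. At a critical point with value $s$, the Hessian of $k_{ij}$ is a positive multiple of that of $g_{ij}-a_s$. If its index is $\iota$, the contribution to $\Phi$ is $H_{ij}[-\iota-1]$.

The same microsupport estimate gives $(\Gamma_{\{s\le s_0\}}G')_{s_0}=0$ for $s_0\in[0,1)$. By the deformation lemma \cite[Prop.~2.7.2]{KS}, $G'$ is locally constant away from the tangencies, and the cone of $G'_1\to G'_0$ is an iterated extension of the $H_{ij}[-\iota]$. For compact supports, extend by zero from $\Int K$ instead, so that $\zeta$ is an outward conormal.
\end{proof}

We will bound the indices as follows. Suppose a real quadratic form $q$ satisfies $q(v)+q(iv)<0$ for all $v\ne0$ in a complex subspace of dimension $c$. If $q\ge0$ on a real subspace $T$ of it, then $T\cap iT=0$. So $q$ has index at least $c$. In particular, $\iota\ge c$ if $a_s$ is strictly plurisubharmonic along a complex $c$-plane of directions in $N$. Likewise $\iota\le n$ if $N=\C^n$ and $-a_s$ is strictly plurisubharmonic.

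\subsection{Perversity of the Hom sheaf}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
In a centered chart, represent $\cF,\cG$ by $E,E'\in\cT(U)$, with microstalks $A_i,A'_j$. Since $\pi$ is finite, it suffices to prove the assertions for $P=\pi_*\sHom(\cF,\cG)$.

We first express $P$ through a $\Sigma$-sheaf; formulas of this kind appear in \cite{Gu,Ike}. Let $p_0,p_+,p'$ send $(x,s,t)\in U\times\R^2$ to $(x,s)$, $(x,s+t)$ and $(x,t)$. Put
\[F=\sHom(p_0^*E,p_+^*E'),\qquad H=p'_*F.\]
The sheaf $F$ vanishes for $s\gg0$ and is locally constant for $s\ll0$, so $p'$ may be treated as proper. The estimates \cite[Props.~5.4.4, 5.4.14]{KS} give $ss^\infty(H)\subset\Sigma$. By \eqref{eq:graded}, off $\Delta$ the sheaf $F$ is locally the sum of the $\Hom(A_i,A'_j)_{\{s\le u_i,\ s+t<u_j\}}$. So $H$ is a $\Sigma$-sheaf with coefficients $\Hom(A_i,A'_j)$.

Recall that $\mu hom(E,E')$ is the microlocalization of $\sHom(p_2^*E,p_1^!E')$ along the diagonal. The $!$-pullback of this sheaf along the embedding $(p_+,p_0)$ is $F[1]$. The embedding is noncharacteristic and carries $\{t=0\}$ isomorphically onto the diagonal. By \cite[Thm.~6.7.1]{KS}, the microlocalization of $F[1]$ along $\{t=0\}$, at the conormal $dt$, is therefore the pushforward of $\mu hom(E,E')|_{\{\tau=1\}}$ to $U\times\R$. Pushing forward to $U$, we get
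\begin{equation}\label{eq:P}
P\cong(\Gamma_{\{t\ge0\}}H)|_{t=0}[1].
\end{equation}

By \eqref{eq:P} and \cite[Thm.~6.4.1]{KS}, each point of $ss(P)$ is a limit of points $(x_k,c_k\eta_k)$ with $(x_k,\eta_k,g_k)\in\Sigma$ and $c_k\to+\infty$. These limits lie in the normal cone, along the zero section, of the complex analytic isotropic set $\{(x,\xi'-\xi)\}\subset T^*U$. This cone is closed, analytic and $\C^*$-conic. It is isotropic, being the special fiber of a family of isotropic varieties. So $P$ is complex constructible \cite[Thm.~8.5.5]{KS}.

Let $\Theta\subset U$ be a compact, real analytic, totally real submanifold. The squared distance $\psi$ to $\Theta$ is strictly plurisubharmonic near $\Theta$. Put $K=\{\psi\le\delta\}$ for small $\delta>0$. We claim that
\begin{equation}\label{eq:artin}
\begin{aligned}
\Gamma(K,P)&\in D^{\le n}&&\text{if all }H_{ij}\in D^{\le0},\\
\Gamma_c(\Int K,P)&\in D^{\ge n}&&\text{if all }H_{ij}\in D^{\ge0}.
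\end{aligned}
\end{equation}

On the subset of $\Sigma$ where $g=0$ and $\eta\in\R^\times d\psi$, the function $\psi$ is constant along arcs and so takes finitely many values. For small $\delta$, this subset thus has no point over $\partial K$. Similarly, $g$ takes finitely many values on the subset where $x\in K$ and $\eta=0$, or $x\in\partial K$ and $\eta\in\R\,d\psi$. Choose $c>0$ such that no nonzero one of these values lies in $[-2c,2c]$.

The pushforward of $H$ under $(\psi,t)$ is subanalytically constructible. For small $\delta$ it is therefore constant in the $\psi$ direction near $(\delta,0)$. So the operation in \eqref{eq:P} commutes with $\Gamma(K,-)$ and with $\Gamma_c(\Int K,-)$. By the choice of $c$, we obtain $\Gamma(K,P)=\Gamma(K,H^{(-c_1,c_2]})$ for all $c_1,c_2\in(0,2c)$, compatibly with the transition maps. The same holds with compact supports.

Take $0<\epsilon<c/(2\delta)$, and put $a=-c-\epsilon\psi$ and $b=c-\epsilon\psi$. The maps
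\[H^{(-c,c]}\to H^{(a,b]}\to H^{(-3c/2,c/2]}\]
exhibit $\Gamma(K,P)$ as a retract of $\Gamma(K,H^{(a,b]})$. A point violating (B) would have $\eta\in\R^\times d\psi$ and $|g|<2c$, hence $g=0$, and we have excluded this. So Lemma~\ref{lem:morse} applies with all $\iota\le n$, giving the first line of \eqref{eq:artin}. The second line follows in the same way from $\pm c+\epsilon\psi$, for which all $\iota\ge n$.

Now let $Z$ be a stratum, of complex dimension $d$, of a Whitney stratification for $P$. Take $\Theta$ to be a totally real $d$-torus in a coordinate ball of $Z$, and let $x\in\Theta$. For small $\delta$, the two complexes in \eqref{eq:artin} are $\Gamma(\Theta,i_Z^*P)$ and $\Gamma(\Theta,i_Z^!P)[-d]$ \cite[Lem.~8.4.7]{KS}. They have $P_x[-d]$ and $(i_Z^!P)_x[-d]$, respectively, as direct summands. So \eqref{eq:artin} gives $i_Z^*P\in D^{\le n-d}$ and $i_Z^!P\in D^{\ge n-d}$, which are the two perversity conditions on $P[n]$. For $\cF,\cG$ in the heart we have $H_{ij}\in D^{\ge0}$, and $H_{ij}$ lies in degree zero if $A_i$ is projective.
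\end{proof}

\section{Extension in codimension three}\label{sec:three}

\subsection{Shells}\label{sec:shells}

Fix a chart and a closed, globally subanalytic, real analytic submanifold $Z\subset U$ of real codimension at least six. Assume that each point of $Z$ has exactly one preimage in $\Lambda$.

A tangent space of $Z$ has image of real dimension at most $2n-7$ in $\mathbb P^{n-1}$. A generic complex $3$-plane $N_0$ therefore meets it only in $0$. After shrinking the chart around any given point of $Z$, we can thus choose a real linear subspace $N\supset N_0$ with two properties: $N$ is complementary to every $T_zZ$, and no slice $(z+N)\cap U$ lies in $\Delta$. Write $r=|y|$ for $y\in N$.

For $z\in Z$, call a point $(z+y,\eta,g)\in\Sigma$ with $y\in N\setminus0$ \emph{$z$-radial} if
\[g>0\qquad\text{and}\qquad\eta|_N=\kappa\,g\,\frac{dr}{r}\]
for some $\kappa\in\R$. We call $\kappa$ its \emph{exponent}. Say that $k>0$ \emph{works at $z$} if every $z$-radial point with $r\le1/k$ has exponent in $[2/3,k]$.

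\begin{lemma}\label{lem:exponent}
There is a closed subanalytic subset $Z'\subset Z$ of smaller dimension such that, near each point of $Z\setminus Z'$, a single $k$ works at all points.
\end{lemma}

\begin{proof}
Suppose that no $k$ works at $z$. By curve selection there is a subanalytic arc of $z$-radial points, parametrized by $r\to0$, on which either $\kappa<2/3$ or $\kappa\to\infty$. Along the arc, $r\,dg/dr=\kappa g$ and $|dg/dr|\le2L$. Also $g\to0$, because $z$ has only one preimage. So the Puiseux expansion of $g$ begins with $cr^\alpha$, where $c>0$ and $\alpha\ge1$. Then $\kappa\to\alpha$, a contradiction.

Thus the increasing subanalytic sets $Z_k=\{z:k\text{ works at }z\}$ cover $Z$. Let $Z'$ be the complement of the union of their interiors. It is closed, and it is subanalytic since $k$ may be treated as a real variable. By Baire's theorem it is nowhere dense, because a subanalytic set with empty interior is nowhere dense.
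\end{proof}

Fix $z_0\in Z\setminus Z'$, and a small compact ball $Q\subset Z$ about $z_0$ on which some $k$ works. Choose a small $r_2\le1/k$ and any $0<r_1\le r_2/16$. Put
\[S=\{y\in N:r_1\le r\le r_2\},\qquad K=Q+S\cong Q\times S.\]
Sections of a stack over $K$ are understood as germs along $K$.

\begin{proposition}\label{prop:shell}
The functor $\St(K)\to\pi_*\cP_\Lambda(K)$ is an equivalence.
\end{proposition}

\begin{proof}
Let $\cF\in\pi_*\cP_\Lambda(K)$, and let $\fG$ be its gerbe of lifts on $K$. We will show that the groupoid $\fG(K)$ is contractible. This says that the functor is an equivalence on underlying groupoids. That suffices, because the functor is additive and maps $V\to V'$ can be recovered as the off-diagonal entries of unipotent automorphisms of $V\oplus V'$.

Put $\rho=r^{1/2}-r_0^{1/2}$, where $0<r_0<r_1$. This function is positive on $K$. It is strictly plurisubharmonic along the translates of $N_0$, since $|y|^{1/2}$ is strictly plurisubharmonic on $\C^n\setminus0$. We have
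\[\frac{r}{\rho}\frac{d\rho}{dr}=\frac1{2(1-\sqrt{r_0/r})}.\]
This is less than $2/3$ at $r=r_2$. We choose $r_0$ so close to $r_1$ that it exceeds $k$ at $r=r_1$.

For $c>0$, the subgroups $1+\cE^{>c\rho}$ of the automorphism groups are preserved by all isomorphisms of lifts. Let $\fG_c$ be the quotient gerbe. For large $c$ we have $\fG_c=\fG$, because $\nu(\varphi)$ is bounded for $\varphi\ne0$. As $c\to0$, these subgroups exhaust $1+\cE^{>0}$. By Lemma~\ref{lem:gerbe}, the colimit of the $\fG_c$ is therefore the terminal stack. Sections over a compact Hausdorff space commute with filtered colimits \cite[\S7.3.4]{HTT}, so $\colim_{c\to0}\fG_c(K)$ is contractible. It remains to show that
\[\fG_{2c}(K)\to\fG_c(K)\]
is an equivalence for every $c>0$.

An object $\sigma$ of $\fG_c(K)$ is given by local lifts and isomorphisms between them, which satisfy the cocycle condition modulo $1+\cE^{>c\rho}$. Conjugation by this group is trivial on $\cE_{x,t}/\cE_{x,t'}$ when $0\le t'-t\le c\rho(x)$. So these quotients glue to a window $\cA$ of width $c\rho$, whose coefficients lie in degree zero. We also have
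\[(1+\cE^{>c\rho})/(1+\cE^{>2c\rho})\cong\cE^{>c\rho}/\cE^{>2c\rho}.\]
Hence the fiber of $\fG_{2c}\to\fG_c$ over $\sigma$ is a gerbe banded by the abelian sheaf $\cA^{(c\rho,2c\rho]}$. The groupoid of global sections of such a gerbe is contractible if $H^0$, $H^1$ and $H^2$ of the band vanish \cite[Ch.~IV]{Gi}. So we need
\begin{equation}\label{eq:vanish}
\Gamma(K,\cA^{(c\rho,2c\rho]})\in D^{\ge3}.
\end{equation}

By proper base change along $K\to Q$, it is enough to prove this on each slice $z+S$. There we apply Lemma~\ref{lem:morse} with $a_s=(1+s)c\rho$. At a point violating (B) we would have $g=a_s>0$ and $\eta|_N=da_s\pm\lambda\,dr$ with $\lambda\ge0$. The sign is $+$ on the inner sphere and $-$ on the outer sphere. Such a point is $z$-radial, with exponent
\[\kappa=\frac r\rho\frac{d\rho}{dr}\pm\frac{\lambda r}{g}.\]
This exceeds $k$ on the inner sphere and is less than $2/3$ on the outer sphere. Both are impossible since $k$ works at $z$, so (B) holds. Each $a_s$ is strictly plurisubharmonic along $N_0$, so every index $\iota$ is at least $3$. This proves \eqref{eq:vanish}.
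\end{proof}

\subsection{Removing the singular set}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Call a closed set $Y\subset\Lambda$ \emph{removable} if $\cP_\Lambda(\Omega)\to\cP_\Lambda(\Omega\setminus Y)$ is an equivalence for every open $\Omega$. This concerns a map of stacks of ordinary categories, so it can be checked on stalks. By two-out-of-three, a closed subset of a removable set is removable. Also, if $Y'\subset Y$ is removable and $Y\setminus Y'$ is removable in $\Lambda\setminus Y'$, then $Y$ is removable.

We show by induction on $d\le2n-6$ that closed subanalytic sets of real dimension $d$ are removable. By the remarks above, we may work locally and discard closed subanalytic sets of dimension less than $d$. In a chart, put $Z=\pi(Y)$ and enlarge $Y$ to $\pi^{-1}(Z)$. After discarding a smaller set, $Z$ is an analytic submanifold and $Y\to Z$ is a covering. In a small chart centered at a point of $Y$, we are then in the situation of Section~\ref{sec:shells}. We discard the preimage of $Z'$ as well.

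Let $z_0\in Z\setminus Z'$, and let $j$ be the inclusion of $U\setminus Z$. Consider the commutative square
\[\begin{array}{ccc}
\St_{z_0}&\longrightarrow&(j_*j^*\St)_{z_0}\\
\downarrow&&\downarrow\\
(\pi_*\cP_\Lambda)_{z_0}&\longrightarrow&(j_*j^*\pi_*\cP_\Lambda)_{z_0}.
\end{array}\]
Since $z_0$ has one preimage, we must show that the bottom arrow is an equivalence. The left arrow is an equivalence by Theorem~\ref{thm:stokes}. The right arrow is one by Proposition~\ref{prop:shell}: take the limit as $r_1\to0$, and then the colimit as $Q$ and $r_2$ shrink.

For the top arrow, note that local systems extend uniquely across $Z$, since its real codimension is at least three. If $Z\subset\Delta$, the functions $\nu$ are the same data on both sides. Otherwise $\pi$ has degree one, and $\nu$ is determined by the local system. So the top arrow is an equivalence, and hence so is the bottom one.
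\end{proof}

\end{document}
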